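\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Polylogarithmic Stochastic Scheduling\\ with Ex Ante Machine Budgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonpreemptive scheduling of $n$ jobs with independent random processing times on $m$ identical machines, where the goal is to minimize the expected weighted sum of completion times. Known guarantees for general distributions grow with the variability of the jobs or, for unit weights, linearly with $m$. We give a polynomial time policy that is an $O(\log^{10} n)$ approximation to the optimal adaptive policy, for all distributions, weights, release dates and numbers of machines. The method comes from the budget feasible mechanisms of \citet{BH}. We regard the machines as a budget that long jobs consume, require this budget to hold only in expectation, and lower it to recover ex post feasibility. Our policy chooses the amount of lowering after it has spent most of the budget.
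\end{abstract}

\section{Introduction}

Suppose that $n$ jobs must be run on a cluster of $m$ identical machines. Each job has a weight, a release date, and a random processing time. The scheduler knows the distributions, but it learns a processing time only by running the job, and a running job cannot be interrupted. It wants to minimize the expected weighted sum of completion times. In standard notation this is the problem $P\,|\,r_j\,|\,\E[\sum w_jC_j]$.

With deterministic processing times the problem has an approximation scheme \citep{Afrati}. With random ones, the guarantees that descend from \citet{MSU} deteriorate as the jobs become more variable. \citet{IMP} removed this dependence for unit weights, at the price of a factor linear in $m$. \citet{GMZ} reduced that factor to about $\sqrt m$ for jobs that take a single nonzero value. These works leave open whether a polylogarithmic ratio can be achieved in polynomial time with no assumption on the distributions or on $m$. We show that it can.

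\paragraph{Overview of Approach.}

\citet{BH} handle a hard budget on random payments in three steps. They relax the budget to hold \emph{ex ante}, that is, in expectation. They solve the relaxation with a slightly lowered budget. They then use independence to show that the true, \emph{ex post}, budget rarely binds. Scheduling has such a budget at every time scale $T$. A job longer than $T$ takes away a machine, and after $m$ such jobs nothing else can start before time $T$.

In procurement, lowering the budget is cheap because the objective is concave. In scheduling it can be very expensive. Take $n\gg m$ jobs of unit weight, each of length one with probability $(m-K)/n$ and of length zero otherwise. For $K=0$ the relaxation starts every job at time zero and costs $m$, whereas every policy pays $\Omega(n/\sqrt m)$. When $K$ is a large multiple of $\sqrt{m\log n}$, the optimum is $O(m)$, but lowering the budget by $2K$ raises the cost to $\Omega(nK/m)$.

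We therefore solve a family of relaxations, with budgets $m-K$ for many values of $K$. The optimal policy sees $K$ more long jobs than expected with probability about $\exp(-K^2/2m)$. When this happens, its schedule is feasible for the budget $m-K$. So we can afford to use that relaxation, as long as we use it with about the same probability.

To choose $K$, our policy spends all but a $1/\mathrm{polylog}(n)$ fraction of the budget and counts the long jobs it has received. The randomness that remains is covered by a margin of $O(\sqrt{m/\log n})$ machines. A margin of this size changes the relevant tail probabilities by only a constant factor. Until $K$ is chosen, a priority rule keeps the policy consistent with every relaxed solution that it may still need.

\paragraph{Related work.}

Without release dates, ordering jobs by weight over expected length is optimal on one machine \citep{Rothkopf}. It is also optimal on many machines for unit weights and stochastically ordered jobs \citep{WVW}. \citet{MSU} introduced linear programming relaxations for the problem. They obtained a constant ratio on one machine and a ratio $O(1+\kappa)$ in general, where $\kappa$ bounds the squared coefficients of variation. See \citet{SSU} and \citet{JS} for extensions and sharper constants.

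The closest works are those of \citet{IMP} and \citet{GMZ}. From them we take the idea of setting aside, at each of logarithmically many scales, the jobs most likely to be long. \citet{IMP} also observed that the natural relaxation can be rounded if $m$ is at least logarithmic and the algorithm receives a constant fraction of extra machines. Our policy receives none. For Bernoulli jobs, \citet{AHSU} gave an approximation scheme when there are constantly many sizes, and a logarithmic approximation in quasi-polynomial time.

The lowered budget of \citet{BH} builds on the contention resolution schemes of \citet{VCZ}. Truncated means are a standard tool for stochastic knapsack \citep{DGV}, where policies that make few observations were recently studied by \citet{BT}. Revising a fluid solution once, after most of the noise has been seen, appears in revenue management \citep{RW}.

\paragraph{Our results.}

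\begin{figure}
\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
 & Processing times & Weights & Ratio\\ \hline\hline
\citet{MSU} & variability at most $\kappa$ & any & $O(1+\kappa)$\\ \hline
\citet{IMP} & any & unit & $O(\log^2 n+m\log n)$\\ \hline
\citet{GMZ} & Bernoulli & unit & $\tilde O(\sqrt m)$\\ \hline
\citet{AHSU} & Bernoulli & unit & $O(\log n)$, quasi-polynomial\\ \hline\hline
Theorem~\ref{t:few} & any & any & $O(m\log^2 n)$\\ \hline
Theorem~\ref{t:main} & any & any & $O(\log^{10} n)$\\ \hline
\end{tabular}
\caption{Approximation ratios against the optimal adaptive policy. Our policies are deterministic, run in polynomial time, and allow release dates.}
\label{f:results}
\end{center}
\end{figure}

Figure~\ref{f:results} compares our bounds with earlier ones. To our knowledge, Theorem~\ref{t:main} is the first guarantee for general distributions that is both independent of the distributions and sublinear in $m$. It also appears to be the first polylogarithmic guarantee in polynomial time even for Bernoulli jobs of unit weight. We have not optimized the exponent. We do not resolve whether a constant ratio is possible.

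\paragraph{Paper Organization.}

Section~\ref{s:prelim} sets up the model. Section~\ref{s:exante} introduces the basic relaxation and the priority rule, and Section~\ref{s:few} applies them when there are few machines. For many machines, Section~\ref{s:plans} compares the lowered relaxations with the optimum, Section~\ref{s:compute} solves them, and Section~\ref{s:policy} combines the solutions into a policy.

\section{Preliminaries}
\label{s:prelim}

The jobs are $N=\{1,\dots,n\}$. Job $j$ has weight $w_j>0$, release date $r_j\ge0$, and processing time $p_j\geq 0$. The $p_j$ are independent, and each is given by a finite list of rational values and probabilities. A \emph{policy} starts released jobs on idle machines, using only the distributions and what it has observed. It may leave machines idle. Its cost is $\E[\sum_j w_jC_j]$, where $C_j$ is the completion time of $j$. Since one machine admits a constant ratio \citep{MSU}, we assume $m\ge2$.

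A random order of the jobs is \emph{predictable} if each job in it is determined by the processing times of the jobs before it. Given those times, the next job has its original distribution. The order in which a deterministic policy starts the jobs is predictable.

We round the weights up to powers of two, which loses a factor of two. We then scale time so that $\sum_j w_j(r_j+\E[p_j])=1$.

\begin{lemma}\label{l:serial}
If any set of jobs is run on one machine from time $s$, by decreasing weight, then these jobs satisfy $\E[\sum_j w_j(C_j-s)]\le n$.
\end{lemma}
\begin{proof}
We have $C_j-s\le\sum(r_{j'}+p_{j'})$, where the sum is over $j$ and its predecessors. All of these jobs have $w_{j'}\ge w_j$.
\end{proof}

Fix a deterministic \emph{benchmark} policy whose cost $\OPT$ is at most twice the infimum over all policies and satisfies $1\le\OPT\le n$. By Lemma~\ref{l:serial} we may assume that $n$ exceeds a large constant. We also assume $m<n$, since otherwise every job can start at its release date. Let $\ell=\lceil\log_2 n\rceil$.

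For $i\in\mathbb Z$ let $T_i=2^i$. A job is \emph{$i$-long} if $p_j>T_i$. For a set $S$ of jobs, define
\[
Q^i(S)=|\{j\in S: p_j>T_i\}|,\qquad U^i(S)=\sum_{j\in S}\min(p_j/T_i,1).
\]
Their ex ante counterparts are the \emph{load} $q^i(S)=\sum_{j\in S}q^i_j$ and the \emph{volume} $u^i(S)=\sum_{j\in S}u^i_j$, where $q_j^i=\Pr[p_j>T_i]$ and $u^i_j=\E[\min(p_j/T_i,1)]$. The \emph{deviation} of $S$ is $d^i(S)=Q^i(S)-q^i(S)$.

Let $A_i$ be the set of jobs that the benchmark starts by time $T_i$, and let $F_i$ be the weight of the jobs that it completes after $T_i$. Then
\begin{equation}\label{e:opt}
w(N\setminus A_i)\le F_i\qquad\text{and}\qquad \sum\nolimits_i T_i\,\E[F_i]\le2\,\OPT .
\end{equation}
The ex post budget constraints are as follows.

\begin{lemma}\label{l:expost}
In every outcome, $Q^i(A_i)\le m$, $\;U^i(A_i)\le2m$, and $U^i(A_i\setminus A_{i-1})\le2(m-Q^i(A_{i-1}))$.
\end{lemma}
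\begin{proof}
On each machine, the jobs of $A_i$ other than the last have total length at most $T_i$. Hence a machine contributes at most $1$ to $Q^i(A_i)$ and at most $2$ to $U^i(A_i)$. A machine with an $i$-long job of $A_{i-1}$ starts no job in $(T_{i-1},T_i]$.
\end{proof}

Conversely, unspent budget gives progress.

\begin{lemma}\label{l:list}
Suppose that $m'$ machines are busy throughout $[s,s')$, that all jobs started in $(s,s')$ belong to $Y$, and that at most $m'-f$ of the jobs started before $s'$ are $i$-long, where $f>0$. Then $s'-s\le T_i(1+U^i(Y)/f)$.
\end{lemma}
\begin{proof}
At every time in $(s+T_i,s')$, at least $f$ machines run jobs of length at most $T_i$. These jobs started after $s$, so they belong to $Y$. Their total length is at most $T_iU^i(Y)$.
\end{proof}

We use the following form of Freedman's inequality.

\begin{theorem}[\citealp{Freedman}]\label{t:freedman}
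Let $X_1,\dots,X_n\in[0,1]$ be adapted to a filtration, with conditional means $\mu_1,\dots,\mu_n$. For $y,v>0$, the probability that some $a$ has $\sum_{s\le a}(X_s-\mu_s)\ge y$ and $\sum_{s\le a}\mu_s\le v$ is at most $\exp(-y^2/(2v+2y/3))$. The same bound holds with $\mu_s-X_s$ in place of $X_s-\mu_s$.
\end{theorem}

A union bound over starting indices and integers $v\le n$ gives a uniform version.

\begin{corollary}\label{c:typical}
There is an absolute constant $C\ge1$ such that the following holds with probability at least $1-n^{-10}$. For every segment of consecutive indices, the sums $X=\sum X_s$ and $\mu=\sum\mu_s$ over the segment satisfy $|X-\mu|\le C(\sqrt{\ell\mu}+\ell)$.
\end{corollary}

When this event holds we call the sequence \emph{typical}. We apply the term to the summands of $Q^i$, $U^i$ and similar statistics along a predictable order.

Our policies work in \emph{epochs}. For a parameter $\Gamma$, epoch $i$ is the interval $[\Gamma T_i,2\Gamma T_i)$. Since $T_i=\sum_{t<i}T_t$, a policy that leaves weight $W_t$ unstarted at the end of each epoch $t$ has cost at most
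\begin{equation}\label{e:cost}
1+2\Gamma\sum\nolimits_t T_t\,\E[W_t].
\end{equation}

\section{The Ex Ante Relaxation and Priorities}
\label{s:exante}

We first relax the volume constraint of Lemma~\ref{l:expost}. This gives a fractional knapsack problem, whose solution identifies the jobs that are \emph{eligible} in each epoch.

\begin{lemma}\label{l:eligible}
One can efficiently compute sets $J_i$ such that $u^i(J_i)\le3m$, every $j\in J_i$ has $r_j\le T_i$ and $w_jT_i\ge1/n$, and $\sum_iT_i\,w(N\setminus J_i)\le4\,\OPT$.
\end{lemma}
\begin{proof}
The start time of $j$ is independent of $p_j$. Hence the numbers $x_j=\Pr[j\in A_i]$ satisfy $\sum_jx_ju^i_j\le2m$. Sort the jobs with $r_j\le T_i$ by decreasing $w_j/u_j^i$. Take the shortest prefix of volume more than $2m$, or all these jobs if there is no such prefix. Its weight is at least $\sum_j w_jx_j$, so it omits weight at most $\E[F_i]$. Obtain $J_i$ by deleting the jobs with $w_jT_i<1/n$. The last claim follows from \eqref{e:opt} and
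\begin{equation}\label{e:light}
\sum_j\ \sum_{i:\,w_jT_i<1/n}w_jT_i\le2. \qedhere
\end{equation}
\end{proof}

An eligible job may still be dangerous for the budget at a later scale. Priorities hold such jobs back.

\begin{definition}
A \emph{priority} $\lambda:N\to(0,\infty]$ has \emph{spread} $\rho\geq 1$ if $w(\{j:\lambda(j)\le x\})\le\rho x$ for all $x>0$. Let $D$ be the set of jobs chosen so far, and let $W=w(N\setminus D)$. A job $j$ is \emph{unlocked} if $W\le2\rho\lambda(j)$. The set $D$ is \emph{safe} if all its members are unlocked.
\end{definition}

Adding an unlocked job to $D$ preserves safety, because $W$ only decreases. Holding back the locked jobs costs little.

\begin{lemma}\label{l:locked}
If $J_i\setminus D$ contains no unlocked job, then $W\le2w(N\setminus J_i)$.
\end{lemma}
\begin{proof}
The locked jobs have $\lambda(j)<W/2\rho$, so they weigh at most $W/2$.
\end{proof}

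\section{Few Machines}
\label{s:few}

In this section we lose a factor of $m$ by counting on only one available machine. It then suffices to exhaust the budget no more often than the benchmark does.

A \emph{class} consists of all jobs of one weight. Let $\mathrm{rank}_i(j)$ be the position of $j$ when its class is sorted by decreasing $q^i_j$. Let $H_i(x)=\{j: w_j\,\mathrm{rank}_i(j)>x\}$.

\begin{lemma}\label{l:dominance}
For all $i$ and $x\ge0$, $\;\Pr[Q^i(H_i(x))\ge m]\le\Pr[F_i>x]$.
\end{lemma}
\begin{proof}
Write $H=H_i(x)$. When the benchmark starts a job $j$, we match it to an unmatched member $j'$ of $H$ in the same class, if one remains. We take $j'=j$ if possible, and otherwise the unmatched member of smallest rank. In the second case $j$ is either outside $H$ or was matched earlier as the member of smallest rank. So $q^i_{j'}\le q^i_j$ always holds.

Generate $p_j$ from a fresh uniform $\xi\in[0,1]$, so that $j$ is $i$-long exactly when $\xi< q_j^i$. Mark $j'$ if $\xi< q^i_{j'}$. Each member of $H$ is matched once and marked by a fresh coin. Hence the number of marks has the distribution of $Q^i(H)$.

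Let $P$ consist of the jobs that precede the $m$th $i$-long job in the start order, with $P=N$ if there is no such job. All jobs outside $P$ complete after $T_i$. If $F_i\le x$, then $P$ misses at most $\lfloor x/w\rfloor$ jobs of the class of weight $w$. In that case all of $H$ is matched to jobs of $P$, and there are at most $Q^i(P)\le m-1$ marks.
\end{proof}

Define
\[
\lambda(j)=w_j\cdot\min\{\mathrm{rank}_i(j): 1/n\le w_jT_i\le n^2\}.
\]
To bound the spread, consider the jobs with $\lambda(j)\le x$. Those with $w_j\le x/n$ weigh at most $x$ in total. The others lie in $O(\ell)$ classes. Each class has $O(\ell)$ values of $i$, and each pair of a class and a value of $i$ contributes weight at most $x$. So $\lambda$ has spread $\rho=O(\ell^2)$.

The policy sets $\Gamma=12m+2$. During epoch $i$, whenever a machine is idle and $J_i$ has an unlocked, unstarted job, it starts such a job. The set $J_i$ is empty for $T_i<1/(n\max_j w_j)$ and equals $N$ for $T_i\ge1/\min_jw_j$, so only polynomially many sets must be computed.

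\begin{theorem}\label{t:few}
This policy is an $O(m\log^2n)$ approximation.
\end{theorem}
\begin{proof}
Let $Y$ be the part of $J_i$ that is unstarted when epoch $i$ begins. Given the history up to then, $U^i(Y)>12m$ has probability at most $1/4$ by Markov's inequality. In that case we use $W_i\le W_{i-1}$.

Otherwise, suppose that $W_i>2w(N\setminus J_i)$. By Lemma~\ref{l:locked}, no machine idles during the epoch. Lemma~\ref{l:list} with $f=1$ then forces $Q^i(D)\ge m$, where $D$ is the set started by the end of the epoch. Therefore
\[
\E[W_i]\le\tfrac14\E[W_{i-1}]+2w(N\setminus J_i)+2\rho\int_0^\infty\Pr[W_i>2\rho x,\ Q^i(D)\ge m]\,dx .
\]
If $W_i>2\rho x$, then safety gives $\lambda(j)>x$ for all $j\in D$. We split the integral at $n^2/T_i$.

Let $x\le n^2/T_i$. Every $j\in D$ has $w_jT_i\ge1/n$. So either $w_j\,\mathrm{rank}_i(j)\ge\lambda(j)>x$ or $w_j>n^2/T_i\ge x$. Thus $D\subseteq H_i(x)$, and by Lemma~\ref{l:dominance} this range contributes at most $\E[F_i]$.

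Let $x>n^2/T_i$. Since $\lambda(j)\le nw_j$, the set $D$ lies in $G=\{j:w_j>x/n\}$. Markov's inequality and the normalization give $q^i(G)\le n/(xT_i)\le1/n$. As $m\ge2$, the integrand is at most $q^i(G)^2\le q^i(G)/n$. This range contributes at most $\sum_jw_jq^i_j\le\E[F_i]$.

Hence $a_i=T_i\E[W_i]$ satisfies $a_i\le a_{i-1}/2+2T_iw(N\setminus J_i)+4\rho T_i\E[F_i]$, and $a_i\to0$ as $i\to-\infty$. By \eqref{e:opt} and Lemma~\ref{l:eligible}, $\sum_ia_i=O(\rho)\OPT$. The theorem follows from \eqref{e:cost}.
\end{proof}

\section{Many Machines and Lowered Budgets}
\label{s:plans}

From now on $\ell^8\le m<n$. With $C$ from Corollary~\ref{c:typical}, set
\[
g=\big\lfloor\sqrt{m/\ell}\big\rfloor,\qquad \Delta=\big\lceil3C\sqrt{m\ell}\,\big\rceil,\qquad \epsilon=\frac1{100C^2\ell^2},\qquad b=\frac{\epsilon m}{\ell}.
\]
Here $g$ is the safety margin, $\Delta$ bounds the noise of a whole budget, and $b$ is the part of the budget that remains when $K$ is chosen. We have $\ell=o(g)$, $\Delta=O(\ell g)$ and $\Delta=o(b)$. For large $n$, every segment of a typical sequence satisfies:
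\begin{itemize}
\item[(T1)] if $\mu\le3\epsilon m$, then $|X-\mu|\le g$;
\item[(T2)] if $\mu\le m$ or $X\le m$, then $|X-\mu|\le\Delta$;
\item[(T3)] $X\le2\mu+g$ and $\mu\le2X+g$.
\end{itemize}
The budget is lowered by an amount $K\in\mathcal K=\{0,g,2g,\dots,2\ell g\}$. Let $\pi_K=\exp(-K^2/2m)$. For all $K\in\mathcal K$ we have $K\le\Delta$, $\;Kg\le2m$, and $\pi_K\ge n^{-3}$.

A relaxed solution covers a run of epochs in which the budget stays nearly exhausted. It ends when a substantial part of the budget is free again.

\begin{definition}
An \emph{$(i,K)$-plan} consists of an end $k\in\{i+1,\dots,i+\ell\}$ and sets $S_i\subseteq\dots\subseteq S_{k-1}$, where all jobs of $S_t$ are released by time $T_t$, such that
\begin{align}
u^i(S_i)&\le5m, \tag{P1}\\
q^t(S_t)&\le m-K &&(i\le t<k),\tag{P2}\\
u^t(S_t\setminus S_{t-1})&\le4\big(m+2\Delta-q^t(S_{t-1})\big)&&(i<t<k),\tag{P3}\\
q^t(S_i)&\ge m-2\epsilon m&&(i<t<k),\tag{P4}\\
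q^k(S_{k-1})&\le m-b.\tag{P5}
\end{align}
Its \emph{cost} is $\sum_{t=i}^{k-1}T_t\,w(N\setminus S_t)$.
\end{definition}

Constraint (P2) is the lowered ex ante budget. Constraint (P4) says that essentially the same jobs occupy the machines throughout the plan. This is why one value of $K$ serves all of its epochs.

We compare plans with a local share of the optimum. Let $G_i=\{j:q_j^i\le\epsilon,\ w_jT_i\ge1/n\}$ and
\[
\OPT_i=T_i\,w(N\setminus G_i)+\sum_{t=i}^{i+\ell-1}T_t\,\E[F_t].
\]
If $q^i_j>\epsilon$, then $T_i<\E[p_j]/\epsilon$. Together with \eqref{e:opt} and \eqref{e:light}, this gives
\begin{equation}\label{e:local}
\sum\nolimits_i\OPT_i\le2/\epsilon+2+2\ell\,\OPT=O(\ell^2)\,\OPT .
\end{equation}

The next lemma says that adaptivity cannot protect the benchmark from bad luck. Its proof, which embeds the long jobs in a Poisson process, is in the appendix.

\begin{lemma}\label{l:unlucky}
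Fix $i$ and $K\in\mathcal K$. With probability $\Omega(\pi_K/\sqrt\ell)$, every prefix $P$ of the benchmark's start order with $|q^i(P\cap G_i)-m|\le b$ has $d^i(P\cap G_i)\ge K+3g$.
\end{lemma}

An unlucky run of the benchmark yields a plan.

\begin{theorem}\label{t:plans}
For every $i$ and $K\in\mathcal K$ there is an $(i,K)$-plan of cost $O(\sqrt\ell)\,\OPT_i/\pi_K$.
\end{theorem}
\begin{proof}
Along the benchmark's start order, consider the statistics $Q^t$, $U^t$ and $Q^i-Q^t$ for $i\le t\le i+\ell$, and the restrictions of $Q^i$ to $G_i$ and to its complement. They are all typical except with probability $O(\ell n^{-10})$. So with probability $\Omega(\pi_K/\sqrt\ell)$ they are typical and the event of Lemma~\ref{l:unlucky} holds. By averaging, we can fix such an outcome with
\[
T_i\,w(N\setminus G_i)+\sum_{t=i}^{i+\ell-1}T_tF_t=O(\sqrt\ell)\,\OPT_i/\pi_K .
\]
In both cases below, the left side bounds the cost of the plan. By Lemma~\ref{l:expost}, (T2) and (T3), we have $u^i(A_i)\le5m$ and $q^t(A_t)\le m+\Delta$ for $i\le t\le i+\ell$.

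\emph{Case 1: $q^i(A_i\cap G_i)\le m-b$.} Take $k=i+1$ and $S_i=A_i\cap G_i$. This is a plan because $K\le b$ and loads decrease with the scale.

\emph{Case 2: $q^i(A_i\cap G_i)>m-b$.} Then $q^i(A_i\setminus G_i)\le2b$. Let $k$ be the first $t>i$ with $q^t(A_{t-1})\le m-b$, and take $S_t=A_t$. Constraints (P1) and (P5) hold.

Consider $t$ with $i<t<k$ and $t\le i+\ell$. We have $q^t(A_{t-1})>m-b$, so $q^t(A_t\setminus A_{t-1})\le2b$. Summing these bounds over the epochs up to $t$ gives
\begin{equation}\label{e:inherit}
q^t(A_t\setminus A_i)\le2\ell b=2\epsilon m,\qquad q^t(A_i)\ge m-b-2(\ell-1)b\ge m-2\epsilon m .
\end{equation}
On the other hand, $q^{i+\ell}(G_i)\le nT_i/T_{i+\ell}\le1$, so $q^{i+\ell}(A_i)\le1+2b$. Thus \eqref{e:inherit} fails at $t=i+\ell$. This shows that $k\le i+\ell$, and (P4) follows.

For (P3), Lemma~\ref{l:expost}, (T3) and (T2) give
\[
u^t(A_t\setminus A_{t-1})\le4\big(m-Q^t(A_{t-1})\big)+g\le4\big(m+2\Delta-q^t(A_{t-1})\big).
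\]
For (P2), let $i\le t<k$ and write
\[
d^t(A_t)=d^i(A_i\cap G_i)+d^i(A_i\setminus G_i)-\big(d^i(A_i)-d^t(A_i)\big)+d^t(A_t\setminus A_i).
\]
The first term is at least $K+3g$ by Lemma~\ref{l:unlucky}. The other three are deviations of segments whose means are at most $2b$, $\Delta+2\epsilon m$ and $2\epsilon m$, by \eqref{e:inherit}. By (T1), each is at most $g$ in absolute value. Hence $d^t(A_t)\ge K$, and $q^t(A_t)\le Q^t(A_t)-K\le m-K$.
\end{proof}

\section{Computing Plans}
\label{s:compute}

A plan has only $O(\ell)$ constraints, so linear programming finds one up to an error smaller than the margin.

\begin{lemma}\label{l:lp}
In polynomial time one can find an end $k$ and nested sets of released jobs $S_i\subseteq\dots\subseteq S_{k-1}$ that satisfy each of (P1)--(P5) up to an additive $g$, and that cost no more than any $(i,K)$-plan.
\end{lemma}
\begin{proof}
Try every $k$. Let $x_{jt}\ge0$, for $t\in\{i,\dots,k-1,\infty\}$, be the fraction of job $j$ that enters at epoch $t$. We require $\sum_tx_{jt}=1$, and $x_{jt}=0$ if $T_t<r_j$. The cost and the at most $3\ell$ constraints (P1)--(P5) are linear in $x$. An optimal vertex has at most $n+3\ell$ positive coordinates, so it splits at most $3\ell$ jobs. Move each split job to the earliest epoch in its support. The cost does not increase, and each constraint changes by at most $15\ell\le g$.
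\end{proof}

From now on, \emph{the $(i,K)$-plan} means the output of Lemma~\ref{l:lp}. We denote its cost by $c(i,K)$ and its first set by $S(i,K)$. We compute it for every $K\in\mathcal K$ and every $i$ in
\[
I=\{i: 1/n\le w_jT_i\le n^7\text{ for some }j\},\qquad |I|=O(n\ell).
\]
The plans determine the priorities. Let
\[
h(i,K)=\frac{c(i,K)+n^{-2}}{T_i},\qquad \lambda(j)=\min\{h(i,K): i\in I,\ K\in\mathcal K,\ j\notin S(i,K)\},
\]
where an empty minimum is $\infty$. By Theorem~\ref{t:plans} and \eqref{e:local}, for large $n$,
\begin{equation}\label{e:range}
n^{-2}\le T_i\,h(i,K)\le n^5 .
\end{equation}

\begin{lemma}\label{l:spread}
This priority has spread $\rho=O(\ell^2)$.
\end{lemma}
\begin{proof}
The jobs with $\lambda(j)\le x$ form the union of the sets $N\setminus S(i,K)$ with $h(i,K)\le x$. Each such set weighs at most $h(i,K)$. The sets with $h(i,K)\le x/n$ contain only jobs of weight at most $x/n$, so their union weighs at most $x$. By \eqref{e:range}, the other sets come from $O(\ell)$ values of $i$. Finally, $|\mathcal K|=2\ell+1$.
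\end{proof}

\section{From Ex Ante to Ex Post}
\label{s:policy}

The policy has two layers. A \emph{listing rule} builds a list of jobs, epoch by epoch, and a \emph{dispatcher} starts them. Let $D$ be the set of listed jobs and $W=w(N\setminus D)$.

\paragraph{The listing rule.}
In an epoch $i$ that is not covered by an earlier commitment, the rule does nothing if $i\notin I$. If $i\in I$, it proceeds as follows.
\begin{enumerate}
\item While $q^i(D)<m-b$ and $J_i\setminus D$ has an unlocked job, append the one of smallest index. If $q^i(D)<m-b$ afterwards, end the epoch.
\item Observe $y=d^i(D)$ and choose the least $K\in\mathcal K$ with $K\ge y+5g$. If there is none, \emph{abort}. If $W\le2\rho\,h(i,K)$, end the epoch.
\item \emph{Commit} to the $(i,K)$-plan $S_i,\dots,S_{k-1}$. Let $z=w(N\setminus S_{k-1})$ and $Z=\{j:\lambda(j)<z/\rho\}$. In each epoch $t=i,\dots,k-1$, append the jobs of $S_t\setminus(D\cup Z)$ by decreasing $u^t_j/q^t_j$. Jobs with $q_j^t=0$ come first.
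\end{enumerate}
The list is defined in every outcome, without reference to the clock. After an abort we complete it by index, for the analysis only. It is a predictable order.

\paragraph{The dispatcher.}
Let $\Gamma$ be a sufficiently large constant times $\ell^4$. In each epoch the dispatcher starts that epoch's jobs in list order, as early as possible, on machines $1,\dots,m-1$. Before Step~2 it waits for time $T_i$. It then knows which listed jobs are $i$-long, and hence it knows $y$. If the rule aborts, or an epoch ends before its steps have been carried out, the dispatcher \emph{falls back}: it runs all unstarted jobs on machine $m$ by decreasing weight.

\medskip
We first show that the priorities keep the needed plans available.

\begin{lemma}\label{l:invariants}
At the start of every epoch $i$ not covered by an earlier commitment, and throughout Step~1, the set $D$ is safe and $q^i(D)\le m-b+g$. In each epoch $t$ of a commitment, $D\subseteq S_t$, and $W\le2w(N\setminus S_t)$ at the end of the epoch.
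\end{lemma}
\begin{proof}
Step~1 preserves the first two properties, since a job has load at most one. So does passing to the next scale. When the rule commits, safety gives $\lambda(j)\ge W/2\rho>h(i,K)$ for all $j\in D$. Hence $D\subseteq S_i$, and $D\subseteq S_t$ holds in each epoch $t$ of the commitment.

The spread gives $w(Z)\le z$. So $W\le w(N\setminus S_t)+z\le2w(N\setminus S_t)$ after epoch $t$. In particular $W\le2z$ when the commitment ends. Every job appended during the commitment has $\lambda(j)\ge z/\rho$, so $D$ is safe again. The load bound at epoch $k$ is (P5).
\end{proof}

Let $W_t$ be the unlisted weight at the end of epoch $t$. If the rule aborts, we set $W_t=0$ from that epoch on.

\begin{lemma}\label{l:listcost}
The rule aborts with probability $o(1/n)$, and otherwise it lists every job. Moreover, $\sum_tT_t\,\E[W_t]=O(\ell^{11/2})\,\OPT$.
\end{lemma}
\begin{proof}
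Fix $i\in I$ and $K\in\mathcal K$. In Step~2, $D$ is a prefix of the list with $q^i(D)\le m$. For $K>6g$, Theorem~\ref{t:freedman} bounds the probability that epoch $i$ reaches Step~2 with $y\ge K-6g$ by
\[
\exp\Big(-\frac{(K-6g)^2}{2m+2K/3}\Big)=O(\pi_K),
\]
where we used $Kg=O(m)$ and $K^3=O(m^2)$. For $K\le6g$ we have $\pi_K=\Omega(1)$. Hence epoch $i$ chooses $K$ with probability $O(\pi_K)$. It aborts with probability $O(\pi_{2\ell g})=O(n^{-2.8})$, and a union bound over $I$ gives the first claim.

An epoch $i$ that ends in Step~1 has $W_i\le2w(N\setminus J_i)$ by Lemma~\ref{l:locked}. Now suppose that it chooses $K$. Then epoch $i$, together with the other epochs of its commitment if there is one, contributes at most $2\rho T_ih(i,K)$ to $\sum_tT_tW_t$. This follows from Step~2 or from Lemma~\ref{l:invariants}. By \eqref{e:range} and Lemma~\ref{l:eligible}, all these epochs have $T_tW_t\le n^6$.

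In each remaining epoch $t$, which lies outside $I$, every unlisted job has $w_jT_t<1/n$. This is clear before $\min I$. Afterwards, induction gives $w_jT_t\le2n^6\le n^7$, and the claim follows from $t\notin I$. So every job is eventually listed, and by \eqref{e:light} these epochs contribute at most $2$. Altogether,
\[
\sum_tT_t\,\E[W_t]\le2+8\,\OPT+O(\rho)\sum_{i\in I}\sum_{K\in\mathcal K}\pi_K\big(c(i,K)+n^{-2}\big).
\]
The factor $\pi_K$ cancels the factor $1/\pi_K$ of Theorem~\ref{t:plans}. By \eqref{e:local}, the double sum is $O(\ell\cdot\sqrt\ell\cdot\ell^2)\OPT$. Lemma~\ref{l:spread} completes the proof.
\end{proof}

It remains to show that the budget holds ex post, with enough room for the dispatcher to keep up.

\begin{lemma}\label{l:timing}
The dispatcher falls back with probability at most $1/n$.
\end{lemma}
\begin{proof}
Assume that the rule does not abort, and that $Q^t$, $U^t$ and $Q^i-Q^t$ are typical along the list for all $i\in I$ and $i\le t\le i+\ell$. This fails with probability $o(1/n)$. We show that the work of each epoch $t$ then takes time $O(\ell^4)T_t$.

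During Step~1, (T2) bounds the number of $i$-long listed jobs by $m-b+g+\Delta\le m-1-b/2$. The appended jobs have $U^i\le7m$ by (T3). By Lemma~\ref{l:list}, they all start within time $O(m/b)T_i=O(\ell^3)T_i$.

Now consider epoch $t$ of a commitment made in epoch $i$. Let $D_0$ be the set observed in Step~2, and let $P\supseteq D_0$ be any prefix of the list reached by the end of epoch $t$. Then
\[
d^t(P)=y-\big(d^i(D_0)-d^t(D_0)\big)+d^t(P\setminus D_0).
\]
Since $D_0\subseteq S_i$, constraints (P2) and (P4) give
\[
q^i(D_0)-q^t(D_0)\le q^i(S_i)-q^t(S_i)\le2\epsilon m+2g.
\]
Since $q^i(D_0)\ge m-b$ and $P\subseteq S_t$, it follows that $q^t(P\setminus D_0)\le b+2\epsilon m+3g$. Both bounds are below $3\epsilon m$, so (T1) gives $d^t(P)\le y+2g\le K-3g$. Therefore
\begin{equation}\label{e:free}
m-1-Q^t(P)\ \ge\ \phi(P):=m-K+2g-q^t(P)\ \ge\ g,
\end{equation}
where the last inequality is (P2).

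Let $Y$ be the set that Step~3 appends in epoch $t$, and let $D_1$ be the set listed before it. We claim that $u^t(Y)=O(\ell^3)\phi(D_1)$. For $t=i$ this holds because $u^i(Y)\le6m$ and $\phi(D_1)\ge b-K\ge b/2$. For $t>i$ we have $D_1\subseteq S_{t-1}$ and $Y\subseteq S_t\setminus S_{t-1}$. Then (P3) gives $u^t(Y)\le4(\phi(D_1)+K+2\Delta)+g$. This is $O(\ell)\phi(D_1)$, since $K\le\Delta=O(\ell g)$.

The order of $Y$ preserves this ratio. If $Y'$ is a prefix of $Y$ with positive load, then
\[
\frac{u^t(Y\setminus Y')}{u^t(Y)}\le1-\frac{q^t(Y')}{q^t(Y)}\le1-\frac{q^t(Y')}{\phi(D_1)}=\frac{\phi(D_1\cup Y')}{\phi(D_1)} .
\]
If $Y'$ has load zero, the right side is one and the outer inequality is trivial.

Group the jobs of $Y$ by the dyadic interval that contains the value of $\phi$ just before they are appended. This gives $O(\ell)$ consecutive groups. A group that begins at value $\phi_0\ge g$ has volume $O(\ell^3)\phi_0$, so it has $U^t=O(\ell^3)\phi_0$ by (T3). It ends with $\phi\ge\phi_0/2-1\ge\phi_0/3$. By \eqref{e:free} and Lemma~\ref{l:list}, starting the group takes time $O(\ell^3)T_t$. Summing over the groups gives $O(\ell^4)T_t$.
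\end{proof}

We can now prove the main result.

\begin{theorem}\label{t:main}
There is a deterministic polynomial time policy for $P\,|\,r_j\,|\,\E[\sum w_jC_j]$, with arbitrary independent processing times, that is an $O(\log^{10}n)$ approximation to the optimal adaptive policy.
\end{theorem}
\begin{proof}
For $m<\ell^8$ use Theorem~\ref{t:few}. Otherwise use the policy of this section, which solves $O(n\ell^3)$ linear programs.

If the dispatcher falls back in epoch $i$, it does so by time $2\Gamma T_i$. Every job that is unstarted at that moment is counted in $W_t$ for all $t<i$. So \eqref{e:cost} accounts for all the cost except the delay after the fallback begins. The unstarted jobs still have their original distributions given the history. By Lemmas~\ref{l:serial} and~\ref{l:timing}, this delay adds at most $n\cdot(1/n)=1$ in expectation. By Lemma~\ref{l:listcost}, the total is $2+O(\ell^4\cdot\ell^{11/2})\OPT=O(\ell^{10})\OPT$.
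\end{proof}

\section{Conclusion}

Stochastic scheduling on identical machines has a polylogarithmic approximation for all distributions and any number of machines. The ex ante relaxation is too weak at the true budget and too costly at a safely lowered one. A family of lowered budgets, each weighted by the probability of the corresponding shortfall, gives a lower bound that a policy can match up to polylogarithmic factors.

The existence of a constant approximation remains open. Our priorities protect the jobs omitted by $O(\log^2 n)$ plans at once, and they pay for each plan separately. A constant ratio would seem to require trading these plans off against one another.

\begin{thebibliography}{}

\bibitem[Afrati et~al.(1999)]{Afrati}
Afrati, F., et al. (1999). Approximation schemes for minimizing average weighted completion time with release dates. In \emph{FOCS}.

\bibitem[Antoniadis et~al.(2025)]{AHSU}
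Antoniadis, A., Hoeksma, R., Schewior, K., and Uetz, M. (2025). Stochastic scheduling with Bernoulli-type jobs through policy stratification. In \emph{FOCS}.

\bibitem[Balkanski and Hartline(2015)]{BH}
Balkanski, E. and Hartline, J.~D. (2015). Bayesian budget feasibility with posted pricing. arXiv:1506.04198.

\bibitem[Barak and Talgam-Cohen(2026)]{BT}
Barak, Z. and Talgam-Cohen, I. (2026). Stochastic knapsack: Semi-adaptivity gaps and improved approximation. arXiv:2602.24042.

\bibitem[Dean et~al.(2008)]{DGV}
Dean, B.~C., Goemans, M.~X., and Vondr\'ak, J. (2008). Approximating the stochastic knapsack problem: The benefit of adaptivity. \emph{Mathematics of Operations Research}, 33(4).

\bibitem[Freedman(1975)]{Freedman}
Freedman, D.~A. (1975). On tail probabilities for martingales. \emph{Annals of Probability}, 3(1).

\bibitem[Gupta et~al.(2023)]{GMZ}
Gupta, A., Moseley, B., and Zhou, R. (2023). Minimizing completion times for stochastic jobs via batched free times. In \emph{SODA}.

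\bibitem[Im et~al.(2015)]{IMP}
Im, S., Moseley, B., and Pruhs, K. (2015). Stochastic scheduling of heavy-tailed jobs. In \emph{STACS}.

\bibitem[J\"ager and Skutella(2018)]{JS}
J\"ager, S. and Skutella, M. (2018). Generalizing the Kawaguchi--Kyan bound to stochastic parallel machine scheduling. In \emph{STACS}.

\bibitem[M\"ohring et~al.(1999)]{MSU}
M\"ohring, R.~H., Schulz, A.~S., and Uetz, M. (1999). Approximation in stochastic scheduling: The power of LP-based priority policies. \emph{Journal of the ACM}, 46(6).

\bibitem[Reiman and Wang(2008)]{RW}
Reiman, M.~I. and Wang, Q. (2008). An asymptotically optimal policy for a quantity-based network revenue management problem. \emph{Mathematics of Operations Research}, 33(2).

\bibitem[Rothkopf(1966)]{Rothkopf}
Rothkopf, M.~H. (1966). Scheduling with random service times. \emph{Management Science}, 12(9).

\bibitem[Skutella et~al.(2016)]{SSU}
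Skutella, M., Sviridenko, M., and Uetz, M. (2016). Unrelated machine scheduling with stochastic processing times. \emph{Mathematics of Operations Research}, 41(3).

\bibitem[Vondr\'ak et~al.(2011)]{VCZ}
Vondr\'ak, J., Chekuri, C., and Zenklusen, R. (2011). Submodular function maximization via the multilinear relaxation and contention resolution schemes. In \emph{STOC}.

\bibitem[Weber et~al.(1986)]{WVW}
Weber, R.~R., Varaiya, P., and Walrand, J. (1986). Scheduling jobs with stochastically ordered processing times on parallel machines to minimize expected flowtime. \emph{Journal of Applied Probability}, 23(3).

\end{thebibliography}

\section*{Appendix}
\subsection*{Deferred proof from Section~\ref{s:plans}}

\begin{proof}[Proof of Lemma~\ref{l:unlucky}]
Let $\Pi$ be a Poisson counting process of rate one, read by a pointer that starts at zero. When the benchmark starts a job $j\in G_i$, advance the pointer until it reaches the next point of $\Pi$ or has moved by $-\ln(1-q^i_j)$, whichever comes first. Declare $j$ to be $i$-long exactly when a point was reached, and draw $p_j$ from the corresponding conditional distribution. Draw the jobs outside $G_i$ independently. By memorylessness, this generates the correct distribution.

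Let $\tau_j$ be the distance moved, with $\tau_j=0$ outside $G_i$. For $j\in G_i$, it has conditional mean $q_j^i$ and is at most $2\epsilon$. Every prefix $P$ satisfies $Q^i(P\cap G_i)=\Pi(\tau(P))$, where $\tau(P)=\sum_{j\in P}\tau_j$. Apply Corollary~\ref{c:typical} to the variables $\tau_j/2\epsilon$. Except with probability $n^{-10}$, every prefix with $q^i(P\cap G_i)\le2m$ has
\begin{equation}\label{e:clock}
|\tau(P)-q^i(P\cap G_i)|\le2C\big(\sqrt{\epsilon\ell m}+\epsilon\ell\big)\le g .
\end{equation}

Let $a=m-2b$, and consider the two independent events
\[
\Pi(a)-a\ge K+5g\qquad\text{and}\qquad \min_{0\le s\le4b}\big(\Pi(a+s)-\Pi(a)-s\big)\ge-g .
\]
Suppose that both hold, along with \eqref{e:clock}. A prefix as in the lemma has $\tau(P)\in[a,a+4b]$. Hence $d^i(P\cap G_i)\ge\Pi(\tau(P))-\tau(P)-g\ge K+3g$, as required.

By Kolmogorov's maximal inequality, the second event has probability at least $1-4b/g^2\ge1/2$. For the first, let $v\ge a$ be an integer. Stirling's formula and the inequality $v\ln(v/a)-(v-a)\le(v-a)^2/2a$ give
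\[
\Pr[\Pi(a)=v]\ge\frac{1}{3\sqrt v}\exp\Big(-\frac{(v-a)^2}{2a}\Big).
\]
At least $g$ integers $v$ have $K+5g\le v-a\le K+7g$. Since $Kg=O(m)$ and $K^2b=O(m^2)$, we have $(K+7g)^2/2a=K^2/2m+O(1)$. So the first event has probability $\Omega(\pi_K\,g/\sqrt m)=\Omega(\pi_K/\sqrt\ell)$. As $\pi_K\ge n^{-3}$, subtracting the failure probability of \eqref{e:clock} preserves this bound.
\end{proof}

\end{document}
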